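# Every KdV–Burgers front is asymptotically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The front of $u_t+uu_x=u_{xx}+\nu u_{xxx}$ joining $1$ to $-1$ is known to be stable for $|\nu|\le 3.9$, for the most part by a computer-assisted proof. We prove, without computer assistance, that it is linearly and nonlinearly asymptotically stable for every $\nu\neq0$. We also prove attraction of arbitrarily large $L^2$ perturbations for a set of $\nu$ strictly larger than the set where the one-bound-state criterion of Barker, Bronski, Hur and Yang holds.

## 1. Introduction

For each $\nu\ne0$ the equation
$$u_t+uu_x=u_{xx}+\nu u_{xxx}\tag{1.1}$$
has a stationary solution $\phi$ with $\phi(\mp\infty)=\pm1$, unique up to translation. It is monotone for $|\nu|\le\frac14$ and has an oscillatory tail otherwise (Bona–Schonbek [2]). Every travelling front reduces to one of these by scaling and a Galilean transformation.

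### Previous results

Pego [13] proved stability of the monotone fronts under small perturbations. Khodja and Naumkin–Shishmarev treated slightly non-monotone fronts; see the account in [1].

Barker, Bronski, Hur and Yang [1] assumed that $-(1-\eta)\partial_x^2+\frac12\phi'$ has exactly one negative eigenvalue for some $\eta>0$. They showed that every $H^2$ perturbation then decays, modulo a time-dependent shift, in $L^p$ for $2<p\le\infty$. They verified the assumption analytically for $|\nu|\le\frac14$ and by validated numerics for $0.2533\le|\nu|\le3.9$. Numerically it fails beyond $|\nu|\approx4.096$.

Chen, Eun, Kang and Shen [5] proved $L^2$ contraction analytically for $\frac14<|\nu|<\frac12$. Stanislavova and Stefanov [16] obtained algebraic decay rates for localized data under the assumption of [1].

Thus stability was known for $|\nu|\le3.9$, as recorded in the recent paper [3]. Numerical experiments [4] suggest stability for all $\nu$, and [1] poses the problem of proving even spectral stability for $|\nu|\gtrsim4.1$. For higher power nonlinearities, oscillatory fronts can be unstable [14].

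### New results

Write $\|\cdot\|$ for the $L^2$ norm. For $\alpha>0$ put
$$X=L^2(\mathbb R,\cosh(2\alpha x)\,dx),\qquad X_0=\Big\{v\in X:\int v=0\Big\}.$$

**Theorem A.** *For every $\nu\ne0$ there are $\alpha,\gamma,\delta,C>0$ with the following properties.*

1. *The linearization of (1.1) at $\phi$ generates a semigroup of norm at most $Ce^{-\gamma t}$ on $X_0$. It has no $L^2$ eigenvalue $\lambda\neq0$ with $\operatorname{Re}\lambda\ge0$.*
2. *If $\|u_0-\phi\|\le\delta$, there is a $C^1$ function $\xi(t)$ such that the solution with data $u_0$ satisfies, for every $j\ge0$,*
$$\sup_{t\ge0}\|u(t)-\phi(\cdot-\xi(t))\|\le C\|u_0-\phi\|,\qquad \lim_{t\to\infty}\|u(t)-\phi(\cdot-\xi(t))\|_{H^j}=0.\tag{1.2}$$
3. *If in addition $u_0-\phi\in X$, then $\|u(t)-\phi(\cdot-\xi_\infty)\|\le Ce^{-\gamma t}\|u_0-\phi\|_X$, where $\xi_\infty=\frac12\int(u_0-\phi)$.*

**Theorem B.** *Let $\mathcal S$ be the set of $\nu\ne0$ for which $-\partial_x^2+\frac12\phi'$ has exactly one negative eigenvalue. There is an open set $\mathcal G\supsetneq\mathcal S$ such that, for $\nu\in\mathcal G$, (1.2) holds for all $u_0\in\phi+L^2$, of any size.*

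Theorem A is the main result: it removes every restriction on $\nu$. Theorem B strengthens the large-data theorem of [1] for (1.1). It includes fronts with more than one bound state, allows $L^2$ data, and gives convergence in $L^2$. We do not quantify $\mathcal G\setminus\mathcal S$, and we do not prove attraction of large perturbations for all $\nu$.

The main step is to exclude nonzero imaginary eigenvalues (§§2–3). For this we use three exact flux identities for the adjoint eigenvalue equation. They are viscous deformations of identities generated by the KdV recursion operator; the use of higher KdV conservation laws in stability theory goes back to Maddocks–Sachs [10] and Nivala–Deconinck [12]. Continuation from the monotone case gives linear stability (§4). The nonlinear results are proved in §§5–6.

## 2. The profile and a weight

Using the symmetry $(x,u,\nu)\mapsto(-x,-u,-\nu)$ and rescaling $x$ and $t$, we replace (1.1) by
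$$u_t+uu_x+u_{xxx}=\varepsilon u_{xx},\qquad \varepsilon=|\nu|^{-1/2}.$$
The profile satisfies $\phi''=\varepsilon\phi'+F$, where $F=\frac12(1-\phi^2)$. Set
$$p=\phi',\quad z=\phi-1,\quad\psi=\phi+1,\quad m=-\frac p\psi,\quad h=\frac{p^2}2+\frac{z^2(\psi+1)}6,\quad R=\sqrt{2h}.$$
Since $h'=\varepsilon p^2$, the function $h$ increases from $0$ to $\frac23$. It follows that $0<\psi<3$ and $|m|<1$. Also
$$m'=\varepsilon m+\tfrac12z+m^2.\tag{2.1}$$
If $\varepsilon\ge2$, then $p<0$.

**In §§2–3 we assume $0<\varepsilon<2$.** The orbit $(\phi,p)$ spirals out of $(1,0)$ and tends to the saddle $(-1,0)$ [2]. Translate so that the zeros of $p$ are $0=x_0>x_1>\cdots$. Those of even index are maxima with $z>0$, and those of odd index are minima with $z<0$. On $(0,\infty)$ we have $p<0$. Put
$$h_0=h(0),\quad R_n=R(x_n),\quad R_{-1}=R(+\infty)=\frac2{\sqrt3},\quad k=1+\frac{\pi\varepsilon}2,\quad\tau=e^{\varepsilon x/2}.$$
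Define $\Gamma=3m^2\mathbf 1_{x>0}$ and
$$\sigma(x)=\varepsilon\int_x^\infty e^{\varepsilon(x-x')}(\Gamma-2m^2)(x')\,dx',\qquad\text{so that}\quad \sigma'=\varepsilon(\sigma+2m^2-\Gamma).\tag{2.2}$$

The purpose of this section is to construct the following weight.

**Proposition 2.1.** *There is an integrable $\ell\ge0$ on $(-\infty,0]$, with $\ell,\ell',\ell''$ bounded and $\ell(0)=\ell'(0)=0$, such that the functions*
$$\Lambda(x)=\varepsilon\int_x^0\ell,\qquad E=\ell''-4\varepsilon\ell'+3\varepsilon^2\ell$$
*satisfy, for $x\le0$,*
$$\tfrac12\sigma+\big(1-\tfrac1{13}\phi^2\big)\ell\ge0,\tag{W1}$$
$$(3\Lambda+6\ell)\phi+\tfrac92E+\big(1+\tfrac12(3\ell-\Lambda)\psi\big)^2\le3.\tag{W2}$$

We first compare successive extrema through the energy $h$, as is also done in [5].

**Lemma 2.2.** *$R_{n-1}\ge kR_n$ for all $n\ge0$. In particular $h_0\le 2/(3k^2)$.*

*Proof.* Let $V(z)=z^2(1+z/3)$ on $(-2,1)$, so that $R^2=p^2+V$. For $0<r<2/\sqrt3$, the set $\{V<r^2\}$ is an interval $(-a,b)$ with $a\ge r\ge b$. By convexity its length satisfies
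$$a+b=r\big[(1-a/3)^{-1/2}+(1+b/3)^{-1/2}\big]\ge2r.$$
On $(x_n,x_{n-1})$, with $x_{-1}=+\infty$, the variable $z$ sweeps over all of $\{V<R_n^2\}$, and
$$R'=\varepsilon|p|\sqrt{1-V/R^2}\ge\varepsilon|p|\,(1-V/R_n^2)_+^{1/2}.$$
Integrating and comparing level sets gives
$$R_{n-1}-R_n\ge\varepsilon\int(1-z^2/R_n^2)_+^{1/2}dz=\tfrac\pi2\varepsilon R_n.\qquad\square$$

Next set $y=z/\tau$ and
$$H=\tau^{-2}\big(h-\tfrac\varepsilon2pz\big)=\tfrac12y'^2+\tfrac12\Big(\frac{\psi+1}3-\frac{\varepsilon^2}4\Big)y^2.$$
The profile equation gives
$$y''+\Big(\frac\psi2-\frac{\varepsilon^2}4\Big)y=0,\qquad H'=\frac\varepsilon{12}zy^2,\qquad H(0)=h_0,\quad H(+\infty)=0.\tag{2.3}$$

**Lemma 2.3.** *If $\varepsilon\le\frac23$, then $0<H\le1.3\,h_0$ on $(-\infty,0]$.*

*Proof.* Positivity is clear. As $x$ decreases, $H$ can grow only on components $(x_-,x_+)$ of $\{x<0:z<0\}$. Such a component contains one minimum $x_n$. Write $z(x_n)=-a$ and $d=2-a$. Then
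$$R_n=a\sqrt{(1+d)/3}\le R_{-1}k^{-2},$$
and so
$$a\le\frac2{k^2},\qquad \frac ad\le\frac1{k^2-1}=\frac1{\pi\varepsilon(1+\pi\varepsilon/4)},\qquad\frac{\varepsilon^2}{2d}=\frac{\varepsilon^2}4\Big(1+\frac ad\Big)\le\frac\varepsilon4.\tag{2.4}$$

Let $\kappa=1-\varepsilon/4$. By convexity, $\kappa^{-2}\le1+\pi\varepsilon/4$ for $\varepsilon\in[0,\frac23]$. On the component, (2.4) gives
$$\frac\psi2-\frac{\varepsilon^2}4\ge\frac{\kappa d}2,\qquad\frac{\psi+1}3-\frac{\varepsilon^2}4\ge\frac{\kappa(1+d)}3.$$
Hence $|y|$ is concave there. Let $Y$ be its maximum, attained at $x_c$. Then
$$y'^2\ge\frac{\kappa d}2(Y^2-y^2),\qquad Y^2\le\frac{6H(x_c)}{\kappa(1+d)}.$$
On each side of $x_c$ we therefore have $\int y^2\le\frac\pi4Y^2(\kappa d/2)^{-1/2}$. By (2.3), $H$ changes on each side by at most $\theta H(x_c)$, where
$$\theta=\frac{\pi\varepsilon a}{8(1+d)}\sqrt{\frac2d}\;\kappa^{-3/2}.$$
By (2.4) and $\kappa^{-3}\le k^2$, we have $\theta^2\le\pi\varepsilon/16\le1-\kappa$. Thus
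$$\log\frac{H(x_-)}{H(x_+)}\le\log\frac{1+\theta}{1-\theta}\le\frac{2\theta}{\sqrt{1-\theta^2}}\le(k^2-1)R_n\,\Xi(R_n).$$
Here $\Xi(R)=\frac{\sqrt6}4d^{-1/2}(1+d)^{-3/2}$, where $d\in(0,2)$ is determined by $R=(2-d)\sqrt{(1+d)/3}$.

The function $\Xi$ is increasing, and $(k^2-1)R_n\le R_{n-2}-R_n$ by Lemma 2.2. The sum over odd $n$ is therefore at most
$$\int_0^{2/\sqrt3}\Xi\,dR=\frac{3\sqrt2}8\int_0^2\frac{\sqrt r\,dr}{(1+r)^2}=\frac{3\sqrt2}8\Big(\arctan\sqrt2-\frac{\sqrt2}3\Big)<0.257<\log1.3.\qquad\square$$

**Lemma 2.4.** *If $\varepsilon\le\frac23$, then $\displaystyle\sigma\ge-\frac{2\,\tau(1-\tau)^2}{3(1+\varepsilon^2)}$ on $(-\infty,0]$.*

*Proof.* Put $\Omega=1-\varepsilon^2/4$. From (2.1) and (2.3),
$$(\tau^{-2}mz)'=\tfrac12y^2-2\tau^{-2}m^2,\qquad (yy')'=2H-2\Omega y^2-\tfrac{10}\varepsilon H'.$$
The first identity and $z>-2$ give
$$\sigma(0)=\frac\varepsilon4\int_0^\infty y^2\ge-\frac32\int_0^\infty H'=\frac32h_0.$$
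For $x\le0$ we have $\sigma=\tau^2(\sigma(0)-I)$, where
$$I=2\varepsilon\int_x^0\tau^{-2}m^2=\frac\varepsilon2\int_x^0y^2-\frac{\varepsilon pz}{\tau^2\psi}.$$
Integrate the second identity over $(x,0)$. Use Lemma 2.3, $yy'\le\tau^{-2}pz$, and $-yy'(0)=\frac\varepsilon2z(0)^2\le\varepsilon h_0$. With $L=\log(1/\tau)$, the result is
$$I\le\frac{h_0}\Omega\Big(1.3L+\frac34+\frac{\varepsilon^2}4\Big)-\frac{\varepsilon pz}{\tau^2}\Big(\frac1\psi-\frac1{4\Omega}\Big).\tag{2.5}$$

We claim that the last term, with its sign, is at most $H/4$. Since $\psi<3<4\Omega$, only the case $pz<0$ matters. In that case
$$\tau^2H\ge|pz|\big(\sqrt{(\psi+1)/3}+\varepsilon/2\big).$$
On $x\le0$ we have $\psi\ge d:=\psi(x_1)$. With $a=2-d$, it therefore suffices to show
$$\frac\varepsilon2+\frac{2\varepsilon a}d\le\sqrt{\frac{1+d}3}.$$

- If $d\ge1$, then (2.4) bounds the left side by $\frac\varepsilon2+\frac2{\pi(1+\pi\varepsilon/4)}$. This convex function is below $0.76<\sqrt{2/3}$ at both ends of $[0,\frac23]$.
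- If $d\le1$, then $2\pi\varepsilon\le k^4-1\le\frac4{3R_1^2}-1=\frac{d^2(1+a)}{a^2(1+d)}\le\frac da\le1$. The left side is then at most $\frac5{4\pi}<\frac1{\sqrt3}$.

This proves the claim. With $D=0.425-0.544\,\varepsilon^2>0$, inequality (2.5) now yields
$$I-\sigma(0)\le\frac{h_0}\Omega(1.3L-D)\le\frac{1.69\,h_0L^2}{4\Omega D}\le\frac{1.69}{6k^2\Omega D}\cdot\frac{(1-\tau)^2}\tau,$$
where we used $L^2\le(1-\tau)^2/\tau$. On $[0,\frac23]$,
$$k^2\ge(1+\varepsilon)(1+2\varepsilon),\qquad(1+\varepsilon)\Omega\ge1+\varepsilon^2,\qquad(1+2\varepsilon)D\ge0.425.$$
The last inequality follows from concavity and the endpoint values. Since $1.69/(6\cdot0.425)<\frac23$, the lemma follows. $\square$

**Proof of Proposition 2.1 for $\varepsilon\le\frac23$.** Put $\omega=(1+\varepsilon^2)^{-1}$ and $\ell=\frac\omega2\tau(1-\tau)^2$. Then
$$\Lambda=\tfrac\omega3(1-\tau)^3,\qquad \tfrac92E=\tfrac9{16}\omega\varepsilon^2(5\tau-3\tau^3)\le2\omega\varepsilon^2.$$
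Since $1-\phi^2/13>\frac23$, Lemma 2.4 gives (W1).

For (W2), note that
$$(3\Lambda+6\ell)\phi\le2\omega(1-\tau)^2(1+2\tau),\qquad-\tfrac12\le\tfrac12(3\ell-\Lambda)\psi\le\omega r,$$
where $r=\frac14(1-\tau)^2(11\tau-2)_+\le\frac14$. The square in (W2) is thus at most $1+\frac94\omega r$. So the left side of (W2) is at most
$$1+2\omega\varepsilon^2+\omega\,(1-\tau)^2\big[2+4\tau+\tfrac9{16}(11\tau-2)_+\big].$$
The factor multiplying the last $\omega$ is at most $2$. This is clear for $\tau\le\frac2{11}$. For larger $\tau$ it equals
$$\tfrac1{16}(1-\tau)^2(14+163\tau)\le\frac{177^3}{108\cdot163^2}<2.$$
Since $1+2\omega\varepsilon^2+2\omega=3$, (W2) holds.

**Proof for $\frac23\le\varepsilon<2$.** Now $k^2>4.19$, so $R_0^2<0.32$ and $R_1<0.28$. Hence $1.7\le\psi\le2.53$ on $x\le0$. Put
$$\mu=R_0^2/1.7^2\le0.462\,k^{-2}<\tfrac19.$$
From $R\le R_0$ we get $m^2+0.3z^2\le\mu$. Choose
$$\ell(x)=1.22\,\varepsilon\int_x^0e^{\varepsilon(x-x')}m(x')^2\,dx'.$$
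Then $\ell'=\varepsilon\ell-1.22\,\varepsilon m^2$, so $\ell(0)=\ell'(0)=0$. Condition (W1) follows from $\sigma/2\ge-\ell/1.22$ and $1.22\,(1-1.53^2/13)>1$.

Next, $\ell+\Lambda=1.22\,\varepsilon\int_x^0m^2\le1.22\,h_0/1.7^2=0.61\mu$. Therefore
$$(3\Lambda+6\ell)\phi\le5.6\mu,\qquad\big(1+\tfrac12(3\ell-\Lambda)\psi\big)^2\le(1+2.32\mu)^2\le1+5.3\mu.$$
By (2.1) and $|m|<\frac13$,
$$E=1.22\,\varepsilon(\varepsilon m^2-mz-2m^3)\le1.22\,\varepsilon\big[(\varepsilon+\tfrac76)m^2+\tfrac12z^2\big]\le1.22\,\varepsilon(\varepsilon+\tfrac76)\mu.$$
The left side of (W2) is therefore at most
$$1+\mu(11+6.5\varepsilon+5.5\varepsilon^2)\le1+k^{-2}(5.1+3.1\varepsilon+2.6\varepsilon^2).$$
This is at most $3$, because $2k^2\ge2+6.28\varepsilon+4.9\varepsilon^2$ and $3.18\varepsilon+2.3\varepsilon^2>3.1$ for $\varepsilon\ge\frac23$. $\square$

## 3. The adjoint equation on the imaginary axis

**Proposition 3.1.** *Let $\lambda\in i\mathbb R\setminus\{0\}$. Suppose that*
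$$G'''+\varepsilon G''+\phi G'=\lambda G,\tag{3.1}$$
*and that $G,G',G''$ decay exponentially at $\pm\infty$. Then $G=0$.*

*Proof.* For complex numbers write $a\cdot b=\operatorname{Re}(\bar ab)$. Multiplication by $\lambda^{\pm1}$ is skew for this product.

**Step 1: three flux identities.** Define
$$\beta=-G'\cdot\lambda^{-1}G'',\qquad P=-\lambda^{-1}(pG''-FG'),\qquad W=G''+\varepsilon G'.$$
Using (3.1), $p'=\varepsilon p+F$ and $F'=-\phi p$, we find
$$\beta'=-\varepsilon\beta-G\cdot G',\qquad P'=-pG,\qquad W'=\lambda G-\phi G',$$
$$G'\cdot P=p\beta,\qquad W\cdot P=p'\beta.$$
Let
$$\begin{aligned}
J_0&=\beta+\tfrac12|G|^2,\\
J_1&=\phi\beta-G\cdot P-3G\cdot W+\tfrac32|G'|^2-\phi|G|^2,\\
J_2&=\Big[\tfrac92|G''|^2-9G'\cdot\lambda G\Big]+3\Big[\phi\,G\cdot W+\phi|G'|^2-p\,G\cdot G'\Big]\\
&\qquad+\Big[|G|^2+\tfrac12|P+\phi G|^2+p'\beta\Big].
\end{aligned}$$
Then
$$J_0'=-\varepsilon\beta,\qquad J_1'=-\varepsilon\big(\phi\beta+3|G'|^2\big),\tag{3.2}$$
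$$J_2'=-\varepsilon\big(9|G''|^2-3\phi|G'|^2+p\,G\cdot G'\big).\tag{3.3}$$
The identities (3.2) follow by direct substitution. For (3.3), the derivatives of the three groups in $J_2$ are
$$\begin{gathered}
-9\varepsilon|G''|^2-9\phi\,G'\cdot G'',\\
9\phi\,G'\cdot G''+3\varepsilon\phi|G'|^2-3(F+\phi^2)\,G\cdot G',\\
(2+\phi^2-F-\varepsilon p)\,G\cdot G'.
\end{gathered}$$
Their sum is (3.3), because $2-2\phi^2-4F=0$.

**Step 2: an integral identity.** Let $s=1-2\varepsilon m+\sigma$. This function is bounded, and (2.1)–(2.2) give $s'=\varepsilon(s-\phi-\Gamma)$. By (3.2),
$$(J_1-sJ_0)'=-\varepsilon\Big(3|G'|^2-\Gamma\beta+\frac{s'}{2\varepsilon}|G|^2\Big).$$
Let $I_\pm$ be the integral of the last parenthesis over $\pm x>0$. Then
$$I_-+I_+=0.\tag{3.4}$$

**Step 3: $I_+>0$ unless $G=0$.** Put $Z=G+P/\psi$. Since $p/\psi$ and $F/\psi$ are bounded, $Z$ decays exponentially. We have $Z'=G'+mZ$ and $m^2\beta=-m\,G'\cdot(Z-G)$. Hence
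$$|G'|^2-m^2\beta=|Z'|^2-m\,Z\cdot Z'-m\,G\cdot G'.$$
Integrating by parts, with $m(0)=0$,
$$I_+=\int_0^\infty\Big(3|Z'|^2+\tfrac32m'|Z|^2+\frac{\tilde\sigma'}{2\varepsilon}|G|^2\Big),\qquad\tilde\sigma=\sigma+\varepsilon m.$$
On $(0,\infty)$ we have $\tilde\sigma'=\varepsilon(\tilde\sigma+z/2)$. Differentiating this equation and (2.1) gives
$$(e^{-\varepsilon x}\tilde\sigma')'=\tfrac\varepsilon2e^{-\varepsilon x}p<0,\qquad(e^{-\varepsilon x}\psi^2m')'=\tfrac12e^{-\varepsilon x}\psi^2p<0.$$
Both $e^{-\varepsilon x}\tilde\sigma'$ and $e^{-\varepsilon x}\psi^2m'$ tend to $0$ at $+\infty$. So $\tilde\sigma'>0$ and $m'>0$, which proves the assertion.

**Step 4: $I_-\ge0$.** All integrals in this step are over $(-\infty,0)$. There $\Gamma=0$ and $s'/(2\varepsilon)=-m'+m^2+\sigma/2$, so
$$I_-=\int\Big(3|G'|^2+2m\,G\cdot G'+\big(m^2+\tfrac\sigma2\big)|G|^2\Big).\tag{3.5}$$
Take $\ell$ and $\Lambda$ from Proposition 2.1. Integrating $(\Lambda J_2)'$ gives
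$$0=\int\Big(\Lambda\big(9|G''|^2-3\phi|G'|^2+p\,G\cdot G'\big)+\ell J_2\Big).\tag{3.6}$$

Write $n=|G'|^2$. By (3.1) and the definition of $W$,
$$-G'\cdot\lambda G=|G''|^2-\tfrac12n''-\tfrac\varepsilon2n'-\phi n,\qquad|G''|^2=|W|^2-\varepsilon n'-\varepsilon^2n.$$
Together with $p'\beta=W\cdot P$, these give
$$\begin{aligned}
J_2={}&\tfrac12|P+\phi G+W|^2+13|W|^2+2\phi\,G\cdot W+|G|^2\\
&-6\phi n-3p\,G\cdot G'-\tfrac92(n''+4\varepsilon n'+3\varepsilon^2n).
\end{aligned}$$
The first line is at least $(1-\phi^2/13)|G|^2$.

Add (3.6) to (3.5) and drop $9\Lambda|G''|^2\ge0$. Integrate the terms containing $n'$ and $n''$ by parts; there are no boundary terms, since $\ell(0)=\ell'(0)=0$. With $p=-m\psi$, we obtain
$$\begin{aligned}
I_-\ge\int\Big\{&\Big(3-(3\Lambda+6\ell)\phi-\tfrac92E\Big)|G'|^2+2\Big(1+\tfrac12(3\ell-\Lambda)\psi\Big)G'\cdot mG+|mG|^2\\
&+\Big(\tfrac\sigma2+\big(1-\tfrac{\phi^2}{13}\big)\ell\Big)|G|^2\Big\}.
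\end{aligned}$$
The first line is a nonnegative quadratic form in $(G',mG)$ by (W2). The second is nonnegative by (W1).

Steps 3 and 4 and (3.4) force $G=0$. $\square$

## 4. Linear stability

We use exponential weights, following Sattinger [15]. The linearized operator is
$$\mathcal Av=-v'''+\varepsilon v''-(\phi v)'.$$
Let $\varepsilon$ range over a compact interval $\mathcal J\subset(0,\infty)$ containing $2$. From now on, translate $\phi$ so that its last zero is at the origin.

The profile is a branch of the stable manifold of a hyperbolic saddle, and it tends to a hyperbolic source at $-\infty$. So $\phi$ and $p$ depend continuously on $\varepsilon$ in $L^\infty$. We can also fix $\alpha>0$ such that, uniformly on $\mathcal J$,
$$|\phi+\operatorname{sgn}x|+|p|\le Ce^{-2\alpha|x|},\qquad6\alpha\le\varepsilon,\qquad4\alpha^2+2\varepsilon\alpha\le\tfrac12.\tag{4.1}$$

### Smoothing and a weighted identity

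Let $S(t)=e^{t(\varepsilon\partial^2-\partial^3)}$. Both $S(t)$ and its conjugates by $e^{\pm\alpha x}$ are Fourier multipliers, of modulus at most $e^{Ct-\varepsilon t\eta^2/2}$ at frequency $\eta$. Hence, for $0<t\le1$,
$$\|S(t)\partial g\|_X\le Ct^{-1/2}\|g\|_X,\qquad\|S(t)\partial(fg)\|_X\le Ct^{-3/4}\|f\|\,\|g\|_X,\tag{4.2}$$
and likewise with $L^2$ in place of $X$.

Duhamel iteration constructs the semigroup $T(t)=e^{t\mathcal A}$ on $X$. It satisfies (4.2), preserves $X_0$, and is smoothing for $t>0$. Moreover $T(1)$ is continuous in $\varepsilon$ in operator norm. This follows from the continuity of $\phi$, the singular Gronwall inequality, and the multiplier bounds
$$\|(S_\varepsilon(t)-S_{\varepsilon'}(t))\partial^j\|_{X\to X}\le C|\varepsilon-\varepsilon'|\,t^{-j/2},\qquad j=0,1.$$

We also use Kato's weighted identity [9]. If $f$ is real and
$$f_t=\mathcal Af-ff_x+b(t)f_x+\rho,\tag{4.3}$$
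then integration by parts gives, for a weight $w(x)$,
$$\frac d{dt}\int wf^2=-\int(2\varepsilon w+3w')f_x^2+\int\Big[w'''+\varepsilon w''+\big(\phi-b+\tfrac23f\big)w'-pw\Big]f^2+2\int wf\rho.\tag{4.4}$$
For the linear equation the term $\frac23f$ is absent.

### Proof of Theorem A(1)

*Essential spectrum.* Take $w=\cosh2\alpha x$ and $\chi=M\operatorname{sech}\alpha x$. By (4.1), $2\varepsilon w+3w'\ge0$. For $M$ large, (4.1) also gives $\chi\ge|p|$ and
$$w'''+\varepsilon w''+\phi w'-(p+2\chi)w\le-\tfrac\alpha2w.$$
Thus (4.4) yields
$$\|e^{t(\mathcal A-\chi)}\|_{X\to X}\le e^{-\alpha t/4}.\tag{4.5}$$
For $t>0$ the operator $\chi T(t)$ is compact on $X$, by smoothing and Rellich's theorem. Therefore
$$T(1)-e^{\mathcal A-\chi}=\int_0^1e^{(1-t)(\mathcal A-\chi)}\chi T(t)\,dt$$
is compact, and $T(1)$ has essential spectral radius less than $1$ on $X$ and on $X_0$. Each spectral point of modulus at least $1$ has a finite-dimensional spectral subspace invariant under the semigroup. It therefore equals $e^\lambda$ for an eigenvalue $\lambda$ of $\mathcal A$.

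*The case $\varepsilon\ge2$* (Pego [13]). Suppose $\mathcal Av=\lambda v$ with $0\ne v\in X_0$, and put $V=\int_{-\infty}^xv$. Then
$$\operatorname{Re}\lambda\,\|V\|^2=-\varepsilon\|V'\|^2+\tfrac12\int p|V|^2<0.$$

*No imaginary eigenvalues on $X_0$ for $\varepsilon<2$.* If $\mathcal Av=0$, then $v''-\varepsilon v'+\phi v=0$. Only multiples of $p$ solve this equation and decay at $+\infty$. Since $\int p=-2$, no nonzero solution lies in $X_0$.

Now let $\lambda\in i\mathbb R\setminus\{0\}$ be an eigenvalue. Compose the spectral projection in $X$ with a left eigenvector of $\mathcal A$ on its range. This gives a nonzero solution $G\in L^2(\operatorname{sech}(2\alpha x)dx)$ of the transposed equation (3.1). By interpolation, $G'$ and $G''$ lie in the same space.

The characteristic roots of (3.1) at $\pm\infty$ solve $\mu^3+\varepsilon\mu^2\mp\mu=\lambda$. If $\mu=b+i\eta\ne0$ and $0\le\pm b\le\alpha$, then
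$$\operatorname{Re}(\mu^3+\varepsilon\mu^2\mp\mu)=b^3+\varepsilon b^2-|b|-(\varepsilon+3b)\eta^2<0.\tag{4.6}$$
So there is no root in that strip. By Perron's theorem [6], every nonzero solution of a linear system with convergent coefficients has an exponential rate equal to the real part of a characteristic root. Hence $(G,G',G'')$ decays exponentially at both ends. This contradicts Proposition 3.1.

*Continuation.* For every $\varepsilon\in\mathcal J$, the operator $T(1)|_{X_0}$ has no spectrum on the unit circle. Its spectral projection for the exterior of the circle is therefore norm continuous in $\varepsilon$. This projection vanishes at $\varepsilon=2$, so it vanishes on all of $\mathcal J$. The spectral radius is thus less than $1$, and
$$\|T(t)\|_{X_0\to X_0}\le Ce^{-\gamma t}.\tag{4.7}$$

Finally, consider an $L^2$ eigenfunction with $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. By (4.6), with $\mu$ replaced by $-\mu$, it lies in $X$. Integrating the eigenvalue equation shows that it lies in $X_0$, contrary to (4.7). $\square$

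## 5. Nonlinear stability

For localized perturbations, the passage from spectral to nonlinear stability is classical [7, 15]. To treat all of $L^2$ we adapt the splitting of Mizumachi [11].

Write $u(x+\xi(t),t)=\phi(x)+v(x,t)$, with $\xi(0)=0$, $\dot\xi=b$ and $v_0=u_0-\phi$. Then $v$ solves (4.3) with $\rho=bp$. We consider two closed versions of (4.3):
$$\text{(a)}\quad b=\tfrac12\int\chi f,\ \ \rho=-\chi f;\qquad\qquad\text{(b)}\quad b=-\int pf,\ \ \rho=bp.$$
These equations, and the one with $b=\rho=0$, have unique local solutions in $C_tL^2$ by (4.2) and contraction. The solutions are smooth for $t>0$, and are global by (4.4) with $w=1$. Iterating the smoothing estimates shows that a solution bounded in $L^2$ is bounded in every $H^j$ for $t\ge1$. Put
$$\mathcal D(f)=\int\big(f_x^2+\operatorname{sech}(\alpha x)f^2\big).$$

**Lemma 5.1.** *Let $f$ solve (a) or (b). If $\sup_t\|f\|<\infty$ and $\int_0^\infty\mathcal D(f)\,dt<\infty$, then $f(t)\to0$ in every $H^j$.*

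*Proof.* The function $\mathcal D(f(t))$ is integrable and is Lipschitz for $t\ge1$, so it tends to $0$. Hence $b\to0$ and $\|f\|_\infty\to0$. Choose $t_0$ such that $|b|+\|f\|_\infty\le\frac12$ for $t\ge t_0$.

Let $\varsigma(x)=(1+e^{-\alpha x})^{-1}$, and for $L>0$ set
$$w=\varsigma(x-L)+\varsigma(-x-L),\qquad\varpi=\varsigma'(x-L)+\varsigma'(x+L).$$
Then $|w'|\le\varpi\le\alpha w$ and $|w'''+\varepsilon w''|\le(\alpha^2+\varepsilon\alpha)\varpi\le\frac14\varpi$. Also
$$\phi w'+\varpi=\psi\,\varsigma'(x-L)-z\,\varsigma'(x+L).$$
By (4.1), this function and $pw$ are both $O(e^{-\alpha L}\operatorname{sech}\alpha x)$. So in either case (4.4) gives
$$\frac d{dt}\int wf^2\le Ce^{-\alpha L}\mathcal D(f)\qquad(t\ge t_0).$$
Consequently $\sup_{t\ge t_0}\int_{|x|>L}f^2\to0$ as $L\to\infty$. Since $\|f\|_\infty\to0$, we get $\|f\|\to0$. Interpolation gives convergence in $H^j$. $\square$

### Proof of Theorem A(2) and (3)

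Let $f$ solve (a) with $f(0)=v_0$, and use its $b$ to define $\xi$. Since $\chi\ge|p|$,
$$\tfrac12\tfrac d{dt}\|f\|^2=-\varepsilon\|f_x\|^2-\int(\chi+\tfrac12p)f^2\le-c\,\mathcal D(f).$$
Thus $\|f(t)\|\le\|v_0\|$, and $\|f(t)\|\to0$ by Lemma 5.1.

By uniqueness, $v=f+g$, where $g$ solves
$$g_t=\mathcal Ag-\partial_x\big(fg+\tfrac12g^2-bg\big)+(\chi f+bp),\qquad g(0)=0.$$
This equation is locally solvable in $X$ by (4.2). The choice of $b$ gives $\chi f+bp\in X_0$, with norm at most $C\|f\|$. By (4.2) and (4.7), after decreasing $\gamma$,
$$\|g(t)\|_X\le C\int_0^t\frac{e^{-\gamma(t-t')}}{(t-t')^{3/4}}\Big[(\|f\|+\|g\|_X)\|g\|_X+\|f\|\Big](t')\,dt'.\tag{5.1}$$
The kernel is integrable. For small $\|v_0\|$, a continuity argument gives $\sup_t\|g\|_X\le C\|v_0\|$. Taking the upper limit in (5.1) then gives
$$\limsup_{t\to\infty}\|g\|_X\le C\delta\limsup_{t\to\infty}\|g\|_X,$$
so $\|g\|_X\to0$. Hence $\|v\|\le C\|v_0\|$ and $\|v\|\to0$. Smoothing and interpolation complete the proof of (1.2).

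Suppose also that $v_0\in X$. Duhamel's formula and (4.5) give
$$\|f(t)\|_X\le e^{-\gamma t}\|v_0\|_X+C\delta\int_0^t\frac{e^{-\gamma(t-t')}}{(t-t')^{3/4}}\|f(t')\|_X\,dt'.$$
For small $\delta$, this and (5.1) imply
$$\|f\|_X+\|g\|_X+|b|\le Ce^{-\gamma t/2}\|v_0\|_X.$$
Finally $\frac d{dt}\int f=-2b$, so $\xi(t)\to\frac12\int v_0$ at the same rate. $\square$

## 6. Large perturbations beyond the one-bound-state condition

We now prove Theorem B. Let $\mathcal H$ be the Hilbert space of $f\in H^1_{\rm loc}$ with $\mathcal D(f)<\infty$. It contains the constants, and $C_c^\infty$ is dense in it. Define
$$q(f)=\varepsilon\int f'^2+\frac12\int pf^2,\qquad Q(f)=q(f)+\Big(\int pf\Big)^2.$$
These bounded forms on $\mathcal H$ depend continuously on $\varepsilon$. As in [1, 8], we use the shift (b), for which
$$\tfrac12\tfrac d{dt}\|v\|^2=-Q(v).\tag{6.1}$$
In the present variables, $\mathcal S$ is the set of $\varepsilon$ for which $q$ has negative index one.

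**The set $\mathcal S$ is not open.** The index is always at least one, because $q(1)=-1$. Having index at least two is an open condition, so $\mathcal S$ is closed in $(0,\infty)$. It is nonempty by [1].

On the other hand, $h$ changes by $O(\varepsilon)$ on each monotone piece of the profile. For small $\varepsilon$, each of the two rightmost decreasing pieces therefore contains a point with $z=0$ and $p\le-1$. Since $p'$ is bounded, $p\le-\frac12$ on two disjoint intervals whose lengths are independent of $\varepsilon$. So the index is at least two for small $\varepsilon$.

By connectedness, $\mathcal S$ is not open. It therefore suffices to prove (1.2), for all data, for every $\varepsilon$ near a given $\varepsilon_*\in\mathcal S$.

**The kernel of $Q$ at $\varepsilon_*$.** Write $f=f_0+c$ with $c$ constant and $\int pf_0=0$. Then $f_0$ is $q$-orthogonal to $1$, so $q(f_0)\ge0$. Hence
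$$Q(f)=q(f_0)+3c^2\ge0.$$
Since $Q-\varepsilon\mathcal D$ is a compact form, $Q$ is coercive on every closed complement of its kernel. If the kernel is trivial, coercivity persists near $\varepsilon_*$, and (6.1) and Lemma 5.1 finish the proof.

Otherwise let $\zeta\ne0$ lie in the kernel. Then $\int p\zeta=0$, $2\varepsilon_*\zeta''=p\zeta$ and $\zeta'\in L^2$. Such a solution is determined by its finite limit at $-\infty$. The kernel is thus one-dimensional, and we normalize $\zeta(-\infty)=1$.

For every $\eta>0$, the form $q(f)-\eta\|f'\|^2$ is negative definite on $\operatorname{span}\{1,\zeta\}$. The analytic result of [1] for $|\nu|\le\frac14$, quoted in §1, therefore forces $\varepsilon_*<2$.

As $x\to-\infty$, (2.3) shows that $y=ze^{-\varepsilon_*x/2}$ is asymptotic in $C^1$ to a nonzero sinusoid. The equation for $\zeta$ gives
$$\zeta\zeta'=\frac z{2\varepsilon_*}+O(e^{\varepsilon_*x}),\qquad\mathcal A\zeta=-\frac{F\zeta+p\zeta'}{2\varepsilon_*}-\phi\zeta'-p\zeta=-p+O(e^{\varepsilon_*x}).$$
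Hence $\zeta$, $\mathcal A\zeta$ and $-\zeta\zeta'$ are linearly independent. Choose $\theta_1,\theta_2,\theta_3\in C_c^\infty$ dual to these three functions, in this order.

**A corrected energy.** The energy does not dissipate in the direction $\zeta$, but the flow leaves that direction. In the spirit of hypocoercivity, we add a term that records this.

For $\varepsilon$ near $\varepsilon_*$, let $v$ solve (b), and put
$$c_i=\int\theta_iv,\qquad N=\mathcal D(v)^{1/2},\qquad r=\mathcal D(v-c_1\zeta)^{1/2}.$$
Then $N\asymp|c_1|+r$ and $|c_2|+|c_3|\le Cr$. Below, $o(1)$ denotes a quantity tending to $0$ as $\varepsilon\to\varepsilon_*$, uniformly in $v$. Coercivity on $\{\int\theta_1f=0\}$ gives
$$Q(v)\ge\kappa_1r^2-o(1)N^2\tag{6.2}$$
with $\kappa_1>0$. Also $|b|\le Cr+o(1)N$. Testing the equation for $v$ against the $\theta_i$ yields
$$\big|\dot c-(0,c_1,c_1^2)\big|\le C\big(r+o(1)N\big)(1+N).$$

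Define
$$\Psi(c)=\frac{c_1c_2+c_1^2c_3}{1+|c|^2}.$$
This function satisfies
$$|\Psi|\le C|c|^2,\qquad|\nabla\Psi|\le C\min(1,|c|),\qquad|\nabla^2\Psi|\le\frac C{1+|c|}.$$
Moreover, the scalar product of $\nabla\Psi(c_1,0,0)$ with $(0,c_1,c_1^2)$ equals $c_1^2$. The Hessian bound gives $|\nabla\Psi(c)-\nabla\Psi(c_1,0,0)|\le Cr/(1+|c_1|)$. Therefore, for $\varepsilon$ near $\varepsilon_*$,
$$\frac d{dt}\Psi(c)\ge c_1^2-CN\big(r+o(1)N\big)\ge\kappa_2N^2-C_1r^2\tag{6.3}$$
with $\kappa_2>0$. No smallness of $v$ has been used.

Fix $\eta>0$ so small that $\eta C_1\le\kappa_1$ and that
$$\mathcal F=\tfrac12\|v\|^2-\eta\Psi(c)$$
is comparable to $\|v\|^2$. By (6.1)–(6.3), for $\varepsilon$ close enough to $\varepsilon_*$,
$$\dot{\mathcal F}\le-\tfrac12\eta\kappa_2\,\mathcal D(v).$$
Thus $\|v(t)\|\le C\|v_0\|$ and $\int_0^\infty\mathcal D(v)\,dt<\infty$. Lemma 5.1 gives (1.2). $\square$

## References

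1. B. Barker, J. C. Bronski, V. M. Hur, Z. Yang, *Asymptotic stability of sharp fronts: analysis and rigorous computation*, arXiv:2112.04700.
2. J. L. Bona, M. E. Schonbek, *Travelling-wave solutions to the Korteweg–de Vries–Burgers equation*, Proc. Roy. Soc. Edinburgh A 101 (1985).
3. J. C. Bronski, O. Clifton, V. M. Hur, *Global asymptotic stability of KdV–Burgers fronts in a weakly two-dimensional model*, arXiv:2609.05697.
4. J. Canosa, J. Gazdag, *The Korteweg–de Vries–Burgers equation*, J. Comput. Phys. 23 (1977).
5. G. Chen, N. Eun, M.-J. Kang, Y. Shen, *Uniform stability of oscillatory shocks for KdV-Burgers equation*, arXiv:2602.22652.
6. W. A. Coppel, *Stability and Asymptotic Behavior of Differential Equations*, Heath, 1965, Chapter IV.
7. P. Howard, K. Zumbrun, *Pointwise estimates and stability for dispersive-diffusive shock waves*, Arch. Ration. Mech. Anal. 155 (2000).
8. M.-J. Kang, A. Vasseur, *$L^2$-contraction for shock waves of scalar viscous conservation laws*, Ann. Inst. H. Poincaré C 34 (2017).
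9. T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).
10. J. H. Maddocks, R. L. Sachs, *On the stability of KdV multi-solitons*, Comm. Pure Appl. Math. 46 (1993).
11. T. Mizumachi, *Asymptotic stability of lattice solitons in the energy space*, arXiv:0711.2134.
12. M. Nivala, B. Deconinck, *Periodic finite-genus solutions of the KdV equation are orbitally stable*, Physica D 239 (2010).
13. R. L. Pego, *Remarks on the stability of shock profiles for conservation laws with dissipation*, Trans. Amer. Math. Soc. 291 (1985).
14. R. L. Pego, P. Smereka, M. I. Weinstein, *Oscillatory instability of traveling waves for a KdV–Burgers equation*, Physica D 67 (1993).
15. D. H. Sattinger, *On the stability of waves of nonlinear parabolic systems*, Adv. Math. 22 (1976).
16. M. Stanislavova, A. G. Stefanov, *Asymptotic attraction with algebraic rates toward fronts of dispersive-diffusive Burgers equations*, arXiv:2504.17745.
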